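\documentclass[10pt]{amsart}

\usepackage{amssymb,amsmath,amsthm,amsfonts}

\newtheorem{lem}{Lemma}
\newtheorem{propn}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem*{conj}{Conjecture}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\A}{\mathbb A}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\VE}{\varepsilon}
\newcommand{\lm}{\lambda}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}

\begin{document}
\title{Thin right triangles and three-colorings of the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We disprove Graham's conjecture that every triangle is avoided by some three-coloring of the plane. If $\lm$ is a sufficiently large real algebraic number, then every three-coloring of $\R^2$, measurable or not, contains a monochromatic right triangle with legs $1$ and $\lm$.
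\end{abstract}
\maketitle

\setlength{\parskip}{5pt}

\section{Introduction}

\subsection{Background}

Identify a triangle $T$ with its set of vertices, and say that a coloring of $\R^2$ \emph{avoids} $T$ if no isometric copy of $T$ is monochromatic. Mirror images count as copies, and the color classes may be arbitrary sets. Let $\chi(T)$ be the least number of colors in a coloring that avoids $T$.

Erd\H{o}s, Graham, Montgomery, Rothschild, Spencer and Straus \cite{E1,E3} observed that $\chi(T)=2$ when $T$ is equilateral, and conjectured that two colors never suffice otherwise. For right triangles this was soon confirmed.

\begin{thm}[Shader \cite{Sh}]\label{shader}
If $T$ is a right triangle, then $\chi(T)\geq3$.
\end{thm}

Later work on two colors includes Shkredov's Fourier analytic treatment of measurable colorings \cite{Shk} and the theorem of Currier, Moore and Yip on three equally spaced collinear points \cite{CMY}. A third color has been expected to suffice in all cases, see \cite[Section 11.1]{G} and \cite{GT}.

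\begin{conj}[Graham]
Every triangle $T$ satisfies $\chi(T)\leq3$.
\end{conj}

Aichholzer and Perz \cite{AP} constructed avoiding colorings for large families of triangles, using three colors for those close to equilateral. B\'ona and T\'oth \cite{BT} proved that three colors cannot avoid a right triangle in $\R^3$. In the plane, as far as we know, no triangle had been shown to require four colors, even for measurable colorings.

\subsection{Thin Right Triangles and Main Result}

Let $T_\lm$ denote the right triangle with legs $1$ and $\lm$. We show that Graham's conjecture fails for thin triangles of this kind.

\begin{thm}\label{main}
There are absolute constants $\lm_0$ and $C$ such that the following hold for all $\lm\geq\lm_0$.
\begin{itemize}
\item[(i)] If $\lm$ is algebraic, then every three-coloring of $\R^2$ contains a monochromatic isometric copy of $T_\lm$. That is, $\chi(T_\lm)\geq4$.
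\item[(ii)] Whether or not $\lm$ is algebraic, every Lebesgue measurable three-coloring of $[0,C\lm]^2$ contains a monochromatic isometric copy of $T_\lm$.
\end{itemize}
\end{thm}

Part (i) applies in particular to all large integers $\lm$ and, after rescaling, to all sufficiently thin Pythagorean triangles.

Our method comes from the work of Lyall and Magyar \cite{LM} on distance graphs in dense sets, which builds on that of Bourgain \cite{B}. Their generalized von Neumann inequality shows that a function at a vertex which is free to turn on a circle may be replaced by its average at a slightly smaller scale, and an energy increment then selects the scale. Once two vertices of a planar triangle are fixed the third cannot turn, so their theorem covers triangles only in dimension three and higher. We therefore never count triangles directly. We use instead that a vertex which has already been averaged no longer obstructs small rotations. This lets us evaluate pair correlations against weights that depend on the coloring at both of the scales $1$ and $\lm$. Such correlations turn out to be enough, chiefly because any three vertices of a $1\times\lm$ rectangle form a copy of $T_\lm$.

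To treat non-measurable colorings we use invariant random colorings of the algebraic numbers, following OpenAI's proof that the plane is not five-colorable \cite{OA}; see \cite{D} and \cite{HHL} for related recent work. The rigidity theorem of that preprint, stated below as Theorem \ref{rigid}, is the only non-classical result that we quote without proof.

\medskip

\noindent
\underline{{\bf Examples of Avoiding Colorings}}

\begin{enumerate}
\item[1.] Suppose that the shortest altitude $h$ of $T$ is at least half of its longest side. Color the strips $\R\times[kh,(k+1)h)$ according to $k$ modulo $3$. The vertical extent of any copy of $T$ lies in $[h,2h]$, so this coloring avoids $T$.

\smallskip

\item[2.] The usual hexagonal seven-coloring, suitably scaled, has no monochromatic pair at a prescribed distance. Hence $\chi(T)\leq7$ for every $T$.
\end{enumerate}

\medskip

\noindent
\emph{Remark on the hypotheses in Theorem \ref{main}}

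The first example and Theorem \ref{shader} give $\chi(T_1)=3$, so some lower bound on $\lm$ is necessary. Our proof uses compactness and gives no numerical value for $\lm_0$. The restriction to algebraic $\lm$ in Part (i) is inherited from Theorem \ref{rigid}.

\section{Invariant Colorings and a Generalized von Neumann Inequality}

We identify $\R^2$ with $\mathbb C$ and write $\A\subseteq\mathbb C$ for the field of algebraic numbers. Let $K=\{u\in\A:|u|=1\}$, and let $G$ be the countable group of maps $z\mapsto uz+b$ with $u\in K$ and $b\in\A$. Let $\Delta\subseteq\R^3$ be the simplex of probability vectors.

\begin{defn}[Counting Function]
An \emph{invariant coloring} is a Borel probability measure $\PP$ on $\Omega=\{1,2,3\}^{\A}$ that is preserved by $c\mapsto c\circ g$ for every $g\in G$. For algebraic $\lm>0$ we set
\[
\Lambda_{\PP}(\lm)=\PP\bigl(\{0,1,i\lm\}\text{ or }\{0,1,-i\lm\}\text{ is monochromatic}\bigr).
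\]
\end{defn}

Every isometric copy of $T_\lm$ in $\A$ is the image of one of these two triangles under an element of $G$. It is therefore monochromatic with probability at most $\Lambda_\PP(\lm)$.

Let $f_j(z)$ be the indicator of the event $c(z)=j$, and put $f(z)=(f_1(z),f_2(z),f_3(z))$. The group $G$ acts on random variables by $(gv)(c)=v(c\circ g)$. This action preserves products and expectations, and $gf(z)=f(gz)$.

The next lemma, proved in Section \ref{smooth}, provides an average of $f$ at each scale $L$. The quantity $\|f_j^L(0)\|_2$ plays the role of the $U^1(L)$-norm in \cite{LM}.

\begin{lem}[Averaging at scale $L$]\label{avg}
For any invariant coloring there are $\Delta$-valued random variables $f^L(z)$, where $L>0$ and $z\in\A$, such that $gf^L(z)=f^L(gz)$ for all $g\in G$ and, for each color $j$,
\begin{align}
\|f_j^L(z)-f_j^L(z')\|_2&\leq |z-z'|/L,\label{lip}\\
\|f_j^L(z)-f_j^{L'}(z)\|_2^2&\leq\|f_j^L(z)\|_2^2-\|f_j^{L'}(z)\|_2^2\qquad\text{if }L\leq L'.\label{energy}
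\end{align}
Moreover, if $s>0$ and $z_0,\dots,z_{N-1}\in\A$ satisfy $|z_k-z_l|\geq s|k-l|$ for all $k,l$, then
\be\label{spread}
\Bigl\|\frac1N\sum_{k=0}^{N-1}\bigl(f_j(z_k)-f_j^L(z_k)\bigr)\Bigr\|_2^2\leq\frac1N+4\Bigl(\frac{L}{sN}\Bigr)^{1/2}.
\ee
\end{lem}

\begin{defn}[Stability under rotations]
A random variable $v:\Omega\to[0,1]$ is \emph{$M$-stable about} $b\in\A$ if
$\|gv-v\|_2\leq M|u-1|$ for every rotation $g(z)=b+u(z-b)$ with $u\in K$.
\end{defn}

These rotations fix $f_j(b)$. Hence if $v$ is $M$-stable about $b$, then so is $vf_j(b)$.

\begin{propn}[Generalized von Neumann]\label{GvN}
Let $0<\VE<1$ and let $v$ be $M$-stable about $b$. If $z\in\A$ and $0<L\leq\VE^5|z-b|$, then
\[
\bigl|\E\bigl[v\,f_j(z)\bigr]-\E\bigl[v\,f_j^L(z)\bigr]\bigr|\leq(M+3)\,\VE.
\]
\end{propn}

We shall apply this at two widely separated scales. Let $\PP_n$ be invariant colorings, with expectations $\E_n$, and let $\lm_n\to\infty$ be positive algebraic numbers. Consider the compact metrizable space
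\[
X=\Delta^{\N\times\A}\times\Delta^{\N\times\A},
\]
whose coordinates we denote by $p^m(a)$ and $q^m(x)$, with $m\geq1$ and $a,x\in\A$. We map $(\Omega,\PP_n)$ to $X$ by setting
\be\label{coords}
p^m(a)=f^{1/m}(a)\qquad\text{and}\qquad q^m(x)=f^{\lm_n/m}(\lm_nx).
\ee
A \emph{test function} is a function $H:X\to[0,1]$ that depends on finitely many coordinates and is Lipschitz in them. We write $H_n$ for its pullback under (\ref{coords}). For any Borel probability measure on $X$, every measurable function $X\to[0,1]$ is an $L^1$ limit of test functions.

\begin{cor}[Two-scale limit]\label{limit}
After passing to a subsequence, there is a Borel probability measure on $X$, with expectation $\E$, and there are $\Delta$-valued random variables $p(a)$ and $q(x)$ on $X$, for $a,x\in\A$, with the following properties.
\begin{itemize}
\item[(a)] Let $H$ be a test function, let $a\neq a'$ lie in $\A$, and let $z_n\in\A$ satisfy $z_n/\lm_n\to x\in\A\setminus\{0\}$. Then for each color $j$,
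\begin{align}
\E_n\bigl[H_n\,f_j(a)\bigr]&\to\E\bigl[H\,p_j(a)\bigr],\label{one}\\
\E_n\bigl[H_n\,f_j(a)f_j(a')\bigr]&\to\E\bigl[H\,p_j(a)p_j(a')\bigr],\label{near}\\
\E_n\bigl[H_n\,f_j(a)f_j(z_n)\bigr]&\to\E\bigl[H\,p_j(a)q_j(x)\bigr].\label{far}
\end{align}
\item[(b)] The law of the family $q=(q(x))_{x\in\A}$ is $G$-invariant, and $\E\bigl(p(0)\,|\,q\bigr)=q(0)$.
\end{itemize}
\end{cor}

\begin{proof}
Pass to a subsequence along which the laws of (\ref{coords}) converge weakly, and equip $X$ with the limit. Inequality (\ref{energy}) passes to the limit and gives
\[
\|p_j^m(a)-p_j^{m'}(a)\|_2^2\leq\|p_j^m(a)\|_2^2-\|p_j^{m'}(a)\|_2^2\qquad\text{for }m\geq m'.
\]
The energies $\|p_j^m(a)\|_2^2$ thus increase with $m$. They are at most $1$, so $p^m(a)$ is Cauchy in $L^2$. Let $p(a)$ be its limit, and define $q(x)$ from $q^m(x)$ in the same way. Since $\lm_n\in\A$, the joint law of the $q^m(x)$ is $G$-invariant for each $n$. Hence so is the law of $q$.

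Under the rotation by $u$ about $b$, estimate (\ref{lip}) shows that each component of the two variables in (\ref{coords}) moves in $L^2(\PP_n)$ by at most
\[
m\,|a-b|\,|u-1|\qquad\text{and}\qquad m\,|x-b/\lm_n|\,|u-1|
\]
respectively. So for fixed $H$ and $b$, the variable $H_n$ is $M$-stable about $b$ with $M$ independent of $n$. If $H$ involves only the coordinates $q^m(x)$, the same is true with $b=\lm_n$.

To prove (\ref{one}), apply Proposition \ref{GvN} with $v=H_n$, $b=a+1$, $z=a$ and $L=1/m$. For $m\geq\VE^{-5}$, weak convergence gives
\[
\limsup_{n\to\infty}\,\bigl|\E_n[H_nf_j(a)]-\E[Hp_j^m(a)]\bigr|\leq(M+3)\,\VE.
\]
Now let $m\to\infty$ and then $\VE\to0$.

To prove (\ref{near}), take $v=H_nf_j(a)$, $b=a$, $z=a'$ and $L=1/m$. For large $m$ we may replace $f_j(a')$ by $f_j^{1/m}(a')$ at a cost of $(M+3)\VE$, where $M$ depends on neither $m$ nor $n$. The resulting expression tends to $\E[Hp_j(a)p_j^m(a')]$, by (\ref{one}) for the test function $Hp_j^m(a')$. Again let $m\to\infty$ and $\VE\to0$.

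For (\ref{far}) we use the same $v$ and $b$, with $z=z_n$ and $L=\lm_n/m$. Since $|z_n-a|\geq|x|\lm_n/2$ for large $n$, the proposition applies once $m\geq2\VE^{-5}/|x|$. Also, by (\ref{lip}),
\[
\|f_j^L(z_n)-f_j^L(\lm_nx)\|_2\leq m\,|z_n/\lm_n-x|\to0.
\]
We then conclude as before, using (\ref{one}) for $Hq_j^m(x)$.

Finally, let $H$ involve only the coordinates $q^m(x)$. Taking $v=H_n$, $b=\lm_n$, $z=0$ and $L=\lm_n/m$, we find in the same way that $\E_n[H_nf_j(0)]\to\E[Hq_j(0)]$. Comparison with (\ref{one}) gives $\E[Hp_j(0)]=\E[Hq_j(0)]$. By approximation this holds for all bounded measurable functions $H$ of $q$, which completes the proof of (b).
\end{proof}

It remains to justify the inequality on which the corollary rests.

\begin{proof}[Proof of Proposition \ref{GvN}]
Put $w(z)=f_j(z)-f_j^L(z)$, so that $|w(z)|\leq1$. Fix an integer $N\geq\VE^{-2}$ and choose $e^{i\theta}\in K$ with $\VE/(2N)\leq\theta\leq\VE/N$. For $0\leq k<N$ let $g_k$ be the rotation about $b$ through the angle $k\theta$, and let $z_k=g_kz$. By invariance,
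\[
\E[v\,w(z)]=\E[(g_kv)\,w(z_k)],
\]
and by stability this differs from $\E[v\,w(z_k)]$ by at most $M\VE$. Averaging in $k$ and applying Cauchy--Schwarz, we obtain
\[
|\E[v\,w(z)]|\leq M\VE+\Bigl\|\frac1N\sum_{k=0}^{N-1}w(z_k)\Bigr\|_2.
\]
We have $|z_k-z_l|\geq s|k-l|$ with $s=\VE|z-b|/(4N)$, and $L/(sN)\leq4\VE^4$. By (\ref{spread}), the square of the last norm is at most $N^{-1}+8\VE^2\leq9\VE^2$.
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Reducing Theorem \ref{main} to a Lower Bound for the Counting Function}

Both parts of the theorem follow from one estimate, which is uniform in the coloring and in $\lm$.

\begin{propn}\label{count}
There are constants $\lm_0\geq1$ and $\delta>0$ such that $\Lambda_\PP(\lm)\geq\delta$ for every invariant coloring $\PP$ and every algebraic $\lm\geq\lm_0$.
\end{propn}

\begin{proof}[Proof that Proposition \ref{count} implies Theorem \ref{main}]
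Let $\lm\geq\lm_0$ be algebraic, and suppose that some three-coloring of the plane avoids $T_\lm$. The colorings of $\A$ that avoid $T_\lm$ then form a non-empty, compact, $G$-invariant subset of $\Omega$. The group $G$ is solvable, hence amenable, so this subset carries an invariant probability measure $\PP$. But then $\Lambda_\PP(\lm)=0$, a contradiction. This proves Part (i).

For Part (ii) let $C=8/\delta$. Extend the given coloring periodically from $Q=[0,C\lm)^2$ to a coloring $\tilde c$ of the plane. Choose $y\in Q$ and $\theta\in[0,2\pi)$ independently and uniformly, and put
\[
c(z)=\tilde c(y+e^{i\theta}z).
\]
The law $\PP$ of the restriction of $c$ to $\A$ is an invariant coloring. Since $c$ is defined on all of $\mathbb C$, the probability $\Lambda_\PP(t)$ makes sense for every real $t>0$. It is continuous in $t$, because translation is continuous in $L^1$ of the torus. Approximating $\lm$ from above by algebraic numbers gives $\Lambda_\PP(\lm)\geq\delta$. The probability that $y$ is within $\lm$ of the boundary of $Q$ is at most $4/C=\delta/2$, so some monochromatic copy of $T_\lm$ lies inside $Q$.
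\end{proof}

\subsection{Proof of Proposition \ref{count}}

Suppose the proposition is false. Then there are invariant colorings $\PP_n$ and algebraic numbers $\lm_n\to\infty$ with $\Lambda_{\PP_n}(\lm_n)\to0$. In particular, given any bounded number of copies of $T_{\lm_n}$ in $\A$, the probability that one of them is monochromatic is $o(1)$. We pass to the subsequence in Corollary \ref{limit} and keep the resulting $p$ and $q$ for the rest of this section. They are determined in two steps.

\begin{lem}\label{half}
Almost surely, $q_j(x)<1/2$ for all $x\in\A$ and all colors $j$.
\end{lem}

\begin{lem}\label{third}
Almost surely, $p(a)=q(x)=(\frac13,\frac13,\frac13)$ for all $a,x\in\A$.
\end{lem}

We postpone the proofs and first derive a contradiction from Lemma \ref{third}. For this we use a ladder of rectangles, a device familiar from the two-color problem \cite{E3}. Its ten rungs are
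\[
\{z_k,\,z_k+1\},\qquad\text{where } z_k=ik\lm_n\text{ and }0\leq k\leq9.
\]
Apply Corollary \ref{limit}(a) with $H=1$, together with Lemma \ref{third} and translation invariance. For any two distinct points $z,z'$ of the ladder we obtain
\be\label{pairs}
\E_n[f_j(z)]\to\tfrac13\qquad\text{and}\qquad\E_n[f_j(z)f_j(z')]\to\tfrac19.
\ee
Each such pair is therefore monochromatic with probability $\frac13+o(1)$.

Two consecutive rungs form a $1\times\lm_n$ rectangle. Let $Y\in\{0,\dots,6\}$ be the number of monochromatic pairs among its vertices, so that $\E_nY\to2$. With probability $1-o(1)$ no three of the vertices share a color, and then $Y\leq2$. It follows that $Y=2$ with probability $1-o(1)$, which means that the rectangle carries two colors, each twice.

When this happens for all nine rectangles and $c(z_0)\neq c(z_0+1)$, every rung carries the same two colors as the first. Thus with probability at least $\frac23-o(1)$ some color is absent from $\{z_0,\dots,z_9\}$. On the other hand, (\ref{pairs}) gives
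\[
\E_n\Bigl(\frac1{10}\sum_{k=0}^9f_j(z_k)-\frac13\Bigr)^2\to\frac1{10}\cdot\frac29=\frac1{45}.
\]
By Chebyshev's inequality each color is absent with probability at most $\frac15+o(1)$. Since $\frac35<\frac23$, this is a contradiction.\qed

\subsection{Proof of Lemma \ref{half}}

Both lemmas use two elementary facts about the graph on $\A$ in which points at distance $1$ are \emph{neighbors}.
\begin{itemize}
\item[(F1)] The graph is connected, since every $z\in\A$ with $|z|\leq2$ is a sum of two elements of $K$.
\item[(F2)] There is no labeling of $\A$ in which neighbors have different labels and, in every unit equilateral triangle, the label of each vertex is a fixed function of the other two labels. In particular the graph has no proper three-coloring.
\end{itemize}
Fact (F2) is the spindle argument of Moser and Moser \cite{MM}. Two points of $\A$ at distance $\sqrt3$ are the tips of two unit equilateral triangles in $\A$ with a common side, so they would have the same label. But $\A$ contains a triangle with sides $\sqrt3,\sqrt3,1$.

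We claim that, almost surely,
\be\label{exclude}
q_j(x)\geq\tfrac12\ \text{ and }\ |x-x'|=1\quad\Longrightarrow\quad q_j(x')=0.
\ee
Granting this, suppose that some $q(x)$ has a component of size at least $\frac12$. At each neighbor of $x$ that component vanishes, so another one is at least $\frac12$. By (F1) every point then has such a component. Choosing one at each point gives, by (\ref{exclude}), a proper three-coloring. This contradicts (F2), and the lemma follows.

By countability and the invariance of $q$, it is enough to prove (\ref{exclude}) for $x=1$ and $x'=0$. Write $\lm=\lm_n$, let $\zeta=(\lm+i)/(\lm-i)\in K$, and put
\[
y_{2k}=\lm\,\zeta^k,\qquad y_{2k+1}=(\lm+i)\,\zeta^k=(\lm-i)\,\zeta^{k+1}.
\]
Each triple $\{0,y_k,y_{k+1}\}$ is a rotation of $\{0,\lm,\lm\pm i\}$, and so is a copy of $T_\lm$. For fixed $k$ we have $y_k-\lm\to ik$ as $n\to\infty$. Fix $N\geq1$ and set
\[
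S=\frac1N\sum_{k=0}^{N-1}\bigl(f_j(y_{2k})-f_j(y_{2k+1})\bigr).
\]
For large $n$, estimate (\ref{spread}) applies with $s=1$ to the points $y_{2k}$, and also to the points $y_{2k+1}$. Since $|y_{2k}-y_{2k+1}|=1$, taking $L=N^{1/5}$ in (\ref{lip}) and (\ref{spread}) gives
\be\label{Ssmall}
\|S\|_2\leq\frac1L+2\Bigl(\frac1N+4\Bigl(\frac LN\Bigr)^{1/2}\Bigr)^{1/2}\leq6N^{-1/5}.
\ee

With probability $1-o(1)$ none of the triples $\{0,y_k,y_{k+1}\}$ with $0\leq k\leq2N-2$ is monochromatic, and in that case
\be\label{zigzag}
f_j(0)\leq f_j(0)\sum_{k=0}^{2N-2}\bigl(1-f_j(y_k)-f_j(y_{k+1})\bigr)+S^2.
\ee
Indeed, if $f_j(0)=1$ then each summand is $0$ or $1$. If they all vanish, then the values $f_j(y_k)$ alternate and $S^2=1$.

Multiply (\ref{zigzag}) by $H_n$, take expectations, and let $n\to\infty$. Since $y_k/\lm_n\to1$, it follows from (\ref{one}), (\ref{far}) and (\ref{Ssmall}) that
\[
\E[H\,p_j(0)]\leq(2N-1)\,\E\bigl[H\,p_j(0)\,(1-2q_j(1))\bigr]+36N^{-2/5}.
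\]
This holds for all test functions, hence for all measurable $H:X\to[0,1]$. Let $H$ be the indicator of the event $q_j(1)\geq\frac12$. The first term on the right is then non-positive, and letting $N\to\infty$ gives $\E[Hp_j(0)]=0$. By Corollary \ref{limit}(b) we conclude that $\E[Hq_j(0)]=0$, which proves (\ref{exclude}).\qed

\subsection{Proof of Lemma \ref{third}}

For $u\in K$ define the vector $t(u)$ by
\[
t_j(u)=1-2q_j(iu).
\]
Its components are positive by Lemma \ref{half}. Because there are exactly three colors, they sum to $3-2=1$.

For $a\in\A$, consider the rectangle with vertices $a$, $a+u$, $a+i\lm_nu$ and $a+u+i\lm_nu$. With probability $1-o(1)$ no three of these share a color, and then
\[
f_j(a)\,\bigl(f_j(a+u)+f_j(a+i\lm_nu)+f_j(a+u+i\lm_nu)-1\bigr)\leq0.
\]
Multiplying by $H_n$ and using Corollary \ref{limit}(a), we get
\[
\E\bigl[H\,p_j(a)\,(p_j(a+u)-t_j(u))\bigr]\leq0
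\]
for every test function $H$. Hence almost surely, for all $a\in\A$, $u\in K$ and all colors $j$,
\be\label{rect}
p_j(a)>0\quad\Longrightarrow\quad p_j(a+u)\leq t_j(u).
\ee

Fix a point of $X$ at which (\ref{rect}) and the conclusion of Lemma \ref{half} hold, and let $P(a)=\{j:p_j(a)>0\}$. If $P(a+u)\subseteq P(a)$, then $p_j(a+u)\leq t_j(u)$ for every $j$. Both sides sum to $1$, so
\be\label{nested}
P(a+u)\subseteq P(a)\quad\Longrightarrow\quad p(a+u)=t(u)\ \text{ and }\ P(a+u)=\{1,2,3\}.
\ee

The hypothesis of (\ref{nested}) holds for at least one pair $(a,u)$. Otherwise the sets at the vertices of each unit equilateral triangle would be pairwise incomparable. Three pairwise incomparable subsets of $\{1,2,3\}$ are either the three singletons or the three pairs, so any two of them determine the third, contrary to (F2).

Thus $P(a)=\{1,2,3\}$ for some $a$. By (\ref{nested}) the same is true at every neighbor of $a$, and so, by (F1), at every point of $\A$. A final application of (\ref{nested}) shows that
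\[
p(a)=t(u)\qquad\text{for all }a\in\A\text{ and }u\in K.
\]

In particular $p(0)$ is almost surely a function of $q$, so $p(0)=q(0)$ by Corollary \ref{limit}(b). Therefore $q_j(0)=1-2q_j(iu)$ for all $u\in K$. By the invariance of $q$, almost surely
\[
q_j(x)=1-2q_j(x+1)\qquad\text{and}\qquad q_j(x+1)=1-2q_j(x)
\]
for all $x\in\A$. These equations force $q_j(x)=\frac13$, and then $p_j(a)=t_j(1)=\frac13$.\qed

\section{Averaging an Invariant Coloring}\label{smooth}

\subsection{The Covariance of a Color Class}

Let $\widehat\A$ be the compact group of characters of the discrete additive group $\A$. The group $K$ acts on it by $(u\gamma)(z)=\gamma(uz)$. The characters $z\mapsto e^{i\xi\cdot z}$ with $\xi\in\R^2$ form a $K$-invariant, $\sigma$-compact subset $\mathcal C$ of $\widehat\A$, and the parametrization by $\xi$ is a Borel isomorphism.

\begin{thm}[OpenAI {\cite[Section 2, ``Rigidity of wild character laws'']{OA}}]\label{rigid}
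The only $K$-invariant Borel probability measure on $\widehat\A$ that gives $\mathcal C$ measure zero is Haar measure.
\end{thm}

Fix an invariant coloring and a color $j$. The function $z\mapsto\E[f_j(z)f_j(0)]$ is positive definite and $K$-invariant. By Bochner's theorem it is the Fourier transform of a $K$-invariant positive measure on $\widehat\A$ of mass at most $1$. Theorem \ref{rigid} shows that the part of this measure outside $\mathcal C$ is a multiple $\beta\geq0$ of Haar measure. Hence
\be\label{cov}
\E[f_j(z)f_j(z')]=\int_{\R^2}e^{i\xi\cdot(z-z')}\,d\mu(\xi)+\beta\,1_{\{z=z'\}},
\ee
where $\mu$ is a positive measure with $\mu(\R^2)+\beta\leq1$. As $K$ is dense in the unit circle, $\mu$ is invariant under all rotations.

This is our only use of Theorem \ref{rigid}. For the invariant colorings that arise in Part (ii) of Theorem \ref{main} the covariance is continuous, and (\ref{cov}) follows from Bochner's theorem on $\R^2$ alone.

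\subsection{Proof of Lemma \ref{avg}}

For a finitely supported real measure $\rho$ on $\A$, put $\widehat\rho(\xi)=\sum_y\rho(y)e^{i\xi\cdot y}$. By (\ref{cov}),
\be\label{planch}
\Bigl\|\sum_y\rho(y)f_j(y)\Bigr\|_2^2=\int|\widehat\rho|^2\,d\mu+\beta\sum_y\rho(y)^2.
\ee
Choose finitely supported probability measures $\rho_k$ on $\A$ that converge weakly to the Gaussian measure on $\R^2$ with Fourier transform $e^{-L^2|\xi|^2}$. Then $\widehat{\rho_k}(\xi)\to e^{-L^2|\xi|^2}$ pointwise and boundedly. Since the Gaussian has no atoms, we also have $\sum_y\rho_k(y)^2\to0$. It follows from (\ref{planch}) that
\[
f^L(z):=\lim_{k\to\infty}\sum_y\rho_k(y)\,f(z+y)
\]
exists in $L^2$ and does not depend on the choice of the $\rho_k$. It is a limit of convex combinations of $\Delta$-valued variables, so it takes values in $\Delta$. Rotating the $\rho_k$ by an element of $K$ does not change their weak limit, so $gf^L(z)=f^L(gz)$.

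Passing to the limit in (\ref{planch}) gives
\[
\|f_j^L(z)-f_j^L(z')\|_2^2=\int|e^{i\xi\cdot z}-e^{i\xi\cdot z'}|^2\,e^{-2L^2|\xi|^2}\,d\mu(\xi)\leq\frac{|z-z'|^2}{L^2},
\]
which is (\ref{lip}). Similarly, for $L\leq L'$,
\[
\|f_j^L(z)-f_j^{L'}(z)\|_2^2=\int\bigl(e^{-L^2|\xi|^2}-e^{-L'^2|\xi|^2}\bigr)^2d\mu\leq\int\bigl(e^{-2L^2|\xi|^2}-e^{-2L'^2|\xi|^2}\bigr)\,d\mu,
\]
which is (\ref{energy}).

Finally put $w(z)=f_j(z)-f_j^L(z)$. For $z\neq z'$ the last term in (\ref{cov}) contributes nothing to $\E[w(z)w(z')]$, because $\max_y\rho_k(y)\to0$. By the rotation invariance of $\mu$,
\[
\E[w(z)w(z')]=\int J_0\bigl(|\xi|\,|z-z'|\bigr)\,\bigl(1-e^{-L^2|\xi|^2}\bigr)^2\,d\mu(\xi),
\]
where the Bessel function $J_0$ is the Fourier transform of normalized arc length on the unit circle. The classical bound $|J_0(r)|\leq r^{-1/2}$ and the inequality $(1-e^{-r^2})^2\leq r^{1/2}$ now give
\[
|\E[w(z)w(z')]|\leq\bigl(L/|z-z'|\bigr)^{1/2}.
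\]
Since $|w|\leq1$, the left side of (\ref{spread}) is at most
\[
\frac1N+\frac2N\sum_{h=1}^{N-1}\Bigl(\frac L{sh}\Bigr)^{1/2}\leq\frac1N+4\Bigl(\frac L{sN}\Bigr)^{1/2},
\]
as required.\qed

\end{document}
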